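\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title[Alfv\'en waves in force-free electrodynamics]{Global existence and stability of Alfv\'en waves in force-free electrodynamics}
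\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that a uniform magnetic field is globally nonlinearly stable in force-free electrodynamics on $\R^{1+3}$, the limit of ideal relativistic magnetohydrodynamics (MHD) in which the field carries all the energy. For incompressible MHD the corresponding theorem goes back to Bardos, Sulem and Sulem. In the force-free system the non-decaying Alfv\'en waves are coupled to fast waves that have the same speed along the field, and to our knowledge only local existence was available near this equilibrium. For small, smooth, compactly supported perturbations without symmetry, we obtain two results:
\begin{enumerate}
\item {\bf Global existence:} the solution is smooth for all time and never loses magnetic dominance.
\item {\bf Stability and scattering:} the perturbation stays small in Sobolev norms, and converges to the sum of two linear Alfv\'en waves and a vacuum electromagnetic wave.
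\end{enumerate}
The proof rests on the separation of counter-propagating Alfv\'en waves, used in a frame boosted along the field. In this frame the Alfv\'en part of the solution obeys the incompressible Els\"asser equations in logarithmic time, up to an integrable error.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Force-free electrodynamics (FFE) describes a perfectly conducting plasma whose inertia and pressure are negligible compared with the energy of the electromagnetic field. It is the standard model for the magnetospheres of pulsars, magnetars and black holes \cite{GJ,BZ,GrJ}. The plasma supplies whatever charge and current are needed to cancel the Lorentz force, and Maxwell's equations become a closed quasilinear system. This system is hyperbolic only while the magnetic field is stronger than the electric field.

A uniform magnetic field carries two kinds of waves. Alfv\'en waves move along the field lines and keep their amplitude. Fast waves spread in all directions. Their interaction is the starting point of the theory of magnetically dominated turbulence \cite{TB}, and collisions of large Alfv\'en waves can destroy magnetic dominance in finite time \cite{LBS}. It is therefore natural to ask whether small localized disturbances can also break down, or whether they persist forever as free waves. We show that they persist.

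\subsection{Problem formulation and literature review}

With the speed of light equal to one, the FFE system reads
\begin{equation}\label{FFE}
\left\{\begin{aligned}
&\p_tB+\na_x\times E=0,\qquad \na_x\cdot B=0,\qquad E\cdot B=0,\\
&\rho E+\mathbf j\times B=0,\qquad\text{where}\quad \rho=\na_x\cdot E,\quad \mathbf j=\na_x\times B-\p_tE.
\end{aligned}\right.
\end{equation}
Solutions are always required to be magnetically dominated, that is, $|E|<|B|$. We perturb the equilibrium $(E,B)=(0,B_0)$ with $B_0=(0,0,1)$.

Write $x=(y,x_3)$ with $y\in\R^2$. The symbols $\na$ and $\Delta$ refer to $y$ only. For $a\in\R^2$ we put $a^\perp=(-a_2,a_1)$ and $\curl a=\p_1a_2-\p_2a_1$, and $\na^\perp=(-\p_2,\p_1)$. We introduce Els\"asser variables $z_\pm$ by
\begin{equation}\label{var}
E=(v^\perp,q),\qquad B=(b,1+\sigma),\qquad z_\pm=v\pm b .
\end{equation}
As long as $1+\sigma>0$, system \eqref{FFE} is equivalent to (see Lemma \ref{lem:els})
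\begin{equation}\label{els}
\left\{\begin{aligned}
&(\p_t\mp\p_3)z_\pm+\na\sigma=\cN_\pm:=\pm\na^\perp q+J^\perp,\\
&(\p_t\pm\p_3)\sigma+\na\cdot z_\pm=0,\\
&q=\frac{z_+^\perp\cdot z_-}{2(1+\sigma)},\qquad J=-\frac{j_+z_-+j_-z_+}{2(1+\sigma)},\qquad j_\pm=\curl z_\pm\mp(\p_t\pm\p_3)q .
\end{aligned}\right.
\end{equation}
In the linearized system, the parts of $z_\pm$ that are divergence free in $y$ have frequencies $\pm\xi_3$. These are the Alfv\'en waves. The gradient parts, together with $\sigma$, have frequencies $\pm|\xi|$. These are the fast waves.

We briefly review earlier work. For incompressible ideal MHD, Bardos, Sulem and Sulem \cite{BSS} obtained global solutions near a uniform field by exploiting the fact that the two Alfv\'en waves move apart. He, Xu and Yu \cite{HXY} and Cai and Lei \cite{CL} turned this mechanism into weighted energy estimates that are uniform in the viscosity, and Wei and Zhang \cite{WZ} allowed the viscosity and the resistivity to differ. Xu and Zhang \cite{XZ} showed that the separation, measured by weights in the characteristic coordinates, can still be used in a large periodic box, on a time interval whose length is logarithmic in the size of the box. See \cite{JRZ,Cai} for recent developments. In all these works the pressure is determined by an elliptic equation, and there are no fast waves.

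For FFE, the characteristic structure was analyzed by Komissarov \cite{Kom}. Pfeiffer and MacFadyen \cite{PM} and Carrasco and Reula \cite{CR} found symmetric hyperbolic formulations, which give local well-posedness. Wave interactions on a uniform field have been studied by formal expansions \cite{TB,Ten} and by simulations \cite{Rip,SMP}, and the loss of magnetic dominance is discussed in \cite{LBS,Miz}. We know of no theorem that controls general perturbations of the uniform field beyond the time given by the local theory.

\subsection{Difficulties, key observations and strategies}

The incompressible argument meets the following obstacles.
\begin{enumerate}
\item[1).] Alfv\'en waves do not decay, and fast waves decay only like $1/t$. The two speeds agree in the directions $\pm B_0$, so a fast wave emitted along the field never leaves the Alfv\'en packet.
\item[2).] The weights of \cite{HXY,XZ} are constant along the Alfv\'en characteristics. Fast waves cross these characteristics, so the weighted energy of the full solution grows.
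\item[3).] The background breaks most of the Lorentz symmetry. Boosts transverse to $B_0$ cost a factor $t$ when they act on an Alfv\'en wave.
\item[4).] The form \eqref{els} displays the null structure but loses derivatives. The symmetric hyperbolic form loses no derivatives but hides the null structure.
\end{enumerate}
We use the proper time $\tau=(t^2-x_3^2)^{1/2}$ and measure the fields in the frame moving with velocity $x_3/t$. Three observations then apply.

{\it (1). A common decay rate.} In this frame both kinds of waves have size $\e/\tau$. This is enough to bound the top-order energy by a power of $\tau$, with no use of the null structure.

{\it (2). Separation in logarithmic time.} After multiplication by $\tau$, the Alfv\'en parts solve the incompressible Els\"asser equations, with $\log\tau$ as time and the rapidity as the coordinate along the field. The separation argument of \cite{BSS,HXY,XZ} applies to these parts alone, without loss of derivatives.

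{\it (3). Weak coupling to the fast waves.} Linear fast waves carry no current, so they do not drive one another at quadratic order. In the moving frame their transverse magnetic field is unusually small, so they drive Alfv\'en waves only weakly. Every term that contains a fast wave decays faster than is needed, by a fixed power of $\tau$.

\smallskip
{\bf Step 1. Global existence.} We bound the top-order energy crudely, and interpolate to recover a few derivatives at the cost of a small power of $\tau$. Observation (3) absorbs this cost. The remaining borderline term is treated by observation (2).

{\bf Step 2. Global dynamics.} We apply Step 1 with several positions of the origin, which yields bounds for all Cartesian derivatives. Scattering then follows from Duhamel's formula.

\smallskip
Several tools are taken from elsewhere. Commuting vector fields and hyperboloidal slices are due to Klainerman \cite{K2,K3}, and our coordinates are those of Bjorken's flow \cite{Bj}. The interior estimate in Lemma \ref{lem:pt} is modeled on Klainerman and Sideris \cite{KS}. The combination of a growing high norm with a decaying low norm appears in \cite{K1,GT}. The symmetrization in Lemma \ref{lem:sym} is Godunov's \cite{God}. A formal reduction of relativistic Alfv\'en waves to Els\"asser equations, in the anisotropic limit, is given in \cite{Ten}.

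\subsection{The characteristic geometries}

The wave $z_\pm$ travels along the level sets of $u_\pm=t\pm x_3$. In the region $u_\pm>0$ we define $\tau$ and $\chi$ by $u_\pm=\tau e^{\pm\chi}$, and we put $D=\tau^{-1}\p_\chi$. Then
\[
\p_t\pm\p_3=e^{\mp\chi}(\p_\tau\pm D),\qquad dt\,dx_3=\tau\,d\tau\,d\chi .
\]
Our perturbations will be supported in the cone $\cC=\{|x|\le t-1\}$, where
\begin{equation}\label{cone}
u_+u_-=\tau^2,\qquad 1\le u_\pm\le\tau^2,\qquad t\le 2t-1\le\tau^2 .
\end{equation}
In particular, each slice $\{\tau=\mathrm{const}\}$ meets $\cC$ in a compact set. In terms of
\[
w_\pm=e^{\pm\chi}z_\pm,\qquad \omega_\pm=e^{\pm\chi}j_\pm,
\]
system \eqref{els} becomes, with the same functions $q$, $J$ and $\cN_\pm$,
\begin{equation}\label{bj}
\left\{\begin{aligned}
&(\p_\tau+\tau^{-1}\mp D)w_\pm+\na\sigma=\cN_\pm=\pm\na^\perp q+J^\perp,\\
&(\p_\tau\pm D)\sigma+\na\cdot w_\pm=0,\\
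&q=\frac{w_+^\perp\cdot w_-}{2(1+\sigma)},\qquad J=-\frac{\omega_+w_-+\omega_-w_+}{2(1+\sigma)},\qquad \omega_\pm=\curl w_\pm\mp(\p_\tau\pm D)q .
\end{aligned}\right.
\end{equation}

Let $\QQ=\na\Delta^{-1}\na\cdot$ and $\PP=I-\QQ$ be the Hodge projections in $y$. We split the solution into its Alfv\'en part $A_\pm$ and its fast part $(\sigma,g,h)$:
\[
A_\pm=\PP w_\pm,\qquad G_\pm=\QQ w_\pm=g\pm h .
\]
Taking sums and differences in \eqref{bj} gives
\begin{align}
&(\tau\p_\tau+1\mp\p_\chi)A_\pm=\tau\PP\cN_\pm,\label{eqA}\\
&\p_\tau\sigma+\na\cdot g=0,\qquad D\sigma+\na\cdot h=0,\qquad \p_\tau g+\na\sigma=-\tau^{-1}g+Dh+\QQ J^\perp,\label{eqF}
\end{align}
and hence
\begin{equation}\label{wave}
(\p_\tau^2+\tau^{-1}\p_\tau-D^2-\Delta)\sigma=\curl J .
\end{equation}

We commute with the vector fields
\[
Z\in\{\p_1,\ \p_2,\ \p_\chi,\ \Omega,\ S\},\qquad \Omega=y^\perp\cdot\na,\qquad S=\tau\p_\tau+y\cdot\na=t\p_t+x\cdot\na_x .
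\]
On $\R^2$-valued functions $\Omega$ acts as a Lie derivative, $\Omega a=y^\perp\cdot\na a-a^\perp$. With this convention each $Z$ commutes with
\begin{equation}\label{comm}
\tau\p_\tau,\qquad \p_\chi,\qquad \tau\na,\qquad \tau\na\cdot,\qquad \tau\curl,\qquad \PP,\qquad \QQ .
\end{equation}
We write $Z^I$ for any product of $|I|$ of these fields.

\subsection{Main results}

On a slice $\{\tau=\mathrm{const}\}$, let $\|\cdot\|$ be the norm of $L^2(d\chi\,dy)$, and set
\[
\|f\|_k=\sum_{|I|\le k}\|Z^If\|,\qquad |f|_k=\sum_{|I|\le k}\|Z^If\|_{L^\infty}.
\]
Our energy functional is
\begin{equation}\label{X}
X_k(\tau)=\tau^{1/2}\|(\sigma,g)\|_k+\tau^{7/6}\|h\|_k+\tau\|(A_+,A_-)\|_k .
\end{equation}
We fix an integer $N_*\ge800$ and put
\[
n=N_*+4,\qquad K=N_*+8,\qquad N=2n=2N_*+8 .
\]
We call a pair $(E_{\rm in},B_{\rm in})$ \emph{admissible} if it is smooth and satisfies $\na_x\cdot B_{\rm in}=0$ and $E_{\rm in}\cdot B_{\rm in}=0$. Its \emph{size} is
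\[
\e=\|(E_{\rm in},B_{\rm in}-B_0)\|_{H^{N+1}(\R^3)} .
\]

\subsubsection{Global well-posedness}

\begin{theorem}[Global existence]\label{thm1}
There are constants $\e_0,C>0$, depending only on $N_*$, with the following property. Prescribe at $t=2$ admissible data of size $\e\le\e_0$ that equal $(0,B_0)$ for $|x|\ge1$. Then \eqref{FFE} has a unique smooth solution on $[2,\infty)\times\R^3$. It equals $(0,B_0)$ outside $\cC$ and satisfies $|B|^2-|E|^2\ge\frac12$. Moreover, for all $\tau\ge2$,
\begin{equation}\label{main1}
X_K(\tau)+\tau\,|(w_+,w_-,\sigma)|_{K-3}\le C\e,\qquad \|\cN_\pm\|_{K-1}\le C\e^2\tau^{-41/20}.
\end{equation}
\end{theorem}

\subsubsection{Stability and dynamics}

\begin{theorem}[Stability and scattering]\label{thm2}
For every $R>0$ there are constants $\e_0,C>0$, depending only on $N_*$ and $R$, with the following property. Prescribe at $t=0$ admissible data of size $\e\le\e_0$ that equal $(0,B_0)$ for $|x|\ge R$. Then \eqref{FFE} has a unique smooth solution for all $t\ge0$, and the following hold.
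\begin{enumerate}
\item {\bf (Stability)} We have $\|(E,B-B_0)(t)\|_{H^{N_*}}\le C\e$, and for $|\beta|\le N_*$,
\begin{equation}\label{main2}
|\p_{t,x}^\beta z_\pm|\le\frac{C\e}{\langle t\pm x_3\rangle},\qquad
|\p_{t,x}^\beta\sigma|\le\frac{C\e}{\langle t+x_3\rangle^{1/2}\langle t-x_3\rangle^{1/2}} .
\end{equation}
\item {\bf (Scattering)} There are $\alpha_\pm\in H^{N_*}(\R^3;\R^2)$ with $\na\cdot\alpha_\pm=0$, and a solution $(E^{\rm vac},B^{\rm vac})\in C(\R;H^{N_*})$ of the vacuum Maxwell equations with $E_3^{\rm vac}=0$, such that
\begin{equation}\label{main3}
\begin{aligned}
&\bigl\|E-E^{\rm vac}-\tfrac12\bigl((\alpha^t_++\alpha^t_-)^\perp,0\bigr)\bigr\|_{H^{N_*}}\\
&\qquad+\bigl\|B-B_0-B^{\rm vac}-\tfrac12\bigl(\alpha^t_+-\alpha^t_-,0\bigr)\bigr\|_{H^{N_*}}\le C\e^2(1+t)^{-1/80},
\end{aligned}
\end{equation}
where $\alpha_\pm^t=\alpha_\pm(y,x_3\pm t)$. Moreover, $\|\alpha_\pm-\PP z_\pm|_{t=0}\|_{H^{N_*}}\le C\e^2$.
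\end{enumerate}
\end{theorem}

\begin{remark}
(1). Admissible data are plentiful: take $B_{\rm in}-B_0\in C_c^\infty$ divergence free and $E_{\rm in}=B_{\rm in}\times V$ with $V\in C_c^\infty$. By the last bound in Theorem \ref{thm2}, the profiles $\alpha_\pm$ are in general nonzero, so the perturbation does not decay in $L^\infty$.

(2). System \eqref{FFE} is invariant under $(E,B)\mapsto\lambda(E,B)$. The hypothesis therefore only says that the background field is strong compared with the perturbation.

(3). Compact support is used in the proof, and we do not treat data with tails. The value of $N_*$, the rate for $\sigma$ in \eqref{main2} and the exponent $1/80$ have not been optimized.
\end{remark}

\noindent{\bf Notations.} We write $r=|y|$ and $\langle s\rangle=(1+s^2)^{1/2}$. The relation $f\lesssim g$ means $f\le Cg$ with $C$ depending only on $N_*$, and $f\sim g$ means $f\lesssim g\lesssim f$.

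\section{Main a priori estimates and proof of Theorem \ref{thm1}}

\subsection{Ansatz for the method of continuity}

For small $\e$, Lemmas \ref{lem:sym}--\ref{lem:speed} give a solution on $2\le t\le9$. The perturbation is supported in $\cC$, and its space-time derivatives of order at most $N+1$ are $O(\e)$ in $L^\infty_tL^2_x$. By \eqref{cone}, this slab contains $\cC\cap\{t\ge2,\ \tau\le4\}$. The trace theorem therefore gives
\begin{equation}\label{init}
X_N(\tau)\lesssim\e\qquad\text{for }2\le\tau\le4 .
\end{equation}

We continue the solution in the time $\tau$ by means of Lemma \ref{lem:sym}. That lemma provides an unknown $U\in\R^6$ such that $U$ and $(w_+,w_-,\sigma)$ are smooth functions of one another, vanishing together, and
\begin{equation}\label{sym}
\cA^0(U)\p_\tau U+\sum_{i=1}^2\cA^i(U)\p_iU+\cA^3(U)DU+\tau^{-1}\mathcal G(U)=0 .
\end{equation}
The matrices $\cA^i$ are symmetric, $\cA^0(0)=I$, $\mathcal G(0)=0$, and $\mathcal G'(0)$ is diagonal and nonnegative. By Lemma \ref{lem:speed}, $U$ remains supported in $\cC$. Since $\PP$ and $\QQ$ act only in $y$, the functions $A_\pm,g,h$ vanish unless $1\le u_\pm\le\tau^2$. They need not have compact support in $y$, but by \eqref{comm} all their norms $\|\cdot\|_k$ are finite.

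Our ansatz is that the solution is smooth on $[2,\tau^*)$ with $\tau^*>4$, and that on this interval
\begin{equation}\label{ansatz}
X_K(\tau)\le\e_1 .
\end{equation}
Here $\e\le\e_1$, and $\e_1$ is small in terms of $N_*$. This is assumed throughout Subsections \ref{ss:pre}--\ref{ss:alf}, where we show that $X_K\lesssim\e+\e_1^2$.

\subsection{Preliminary estimates}\label{ss:pre}

\subsubsection{Products and compositions}

The Sobolev inequality on $\R^3_{\chi,y}$ and the Leibniz rule give
\begin{equation}\label{leib}
|f|_k\lesssim\|f\|_{k+2},\qquad \|f_1f_2\|_k\lesssim\|f_1\|_k|f_2|_k,\qquad \|f_1f_2\|_k\lesssim\|f_1\|_k|f_2|_{[k/2]}+|f_1|_{[k/2]}\|f_2\|_k .
\end{equation}

\begin{lemma}\label{lem:prod}
We have $|U|_n\lesssim\e_1\tau^{-1/2}$. For $1\le k\le N$,
\begin{align}
&\|U\|_k\sim\|(w_+,w_-,\sigma)\|_k\lesssim\tau^{-1/2}X_k,\qquad |U|_k\sim|(w_+,w_-,\sigma)|_k,\label{p1}\\
&\|q\|_k+\|\p_\tau q\|_{k-1}\lesssim|U|_n\|U\|_k,\label{p2}\\
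&\|\omega_\pm\|_{k-1}\lesssim\tau^{-1}X_k,\qquad \|J\|_{k-1}\lesssim\e_1\tau^{-3/2}X_k .\label{p3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{ansatz} and \eqref{leib}, $|(w_+,w_-,\sigma)|_{K-2}\lesssim\e_1\tau^{-1/2}$. The chain rule gives the same bound for $U$.

When at most $N+1$ derivatives are distributed over a product, at most one factor receives more than $n$ of them. Hence, for a smooth function $\Phi$ with $\Phi(0)=0$,
\begin{equation}\label{comp}
\|\Phi(U)\|_k\lesssim\|U\|_k,\qquad |\Phi(U)|_k\lesssim|U|_k ,
\end{equation}
and a factor $|U|_n$ is gained if also $\Phi'(0)=0$. The same holds with $(w_+,w_-,\sigma)$ in place of $U$. This proves \eqref{p1}. It also proves \eqref{p2}, because $q$ vanishes to second order at $U=0$ and $\p_\tau U$ can be eliminated by \eqref{sym}.

Since $\curl w_\pm=\curl A_\pm$, we obtain
\[
\|\omega_\pm\|_{k-1}\lesssim\|A_\pm\|_k+|U|_n\|U\|_k\lesssim\tau^{-1}X_k .
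\]
As $n+3\le K$, this yields $|\omega_\pm|_n\lesssim\e_1\tau^{-1}$. The bound for $J$ now follows from \eqref{comp} and the last inequality in \eqref{leib}.
\end{proof}

\subsubsection{Pointwise decay}

\begin{lemma}[Sobolev inequalities]\label{lem:sob}
For a function $F$ of $(\chi,y)$ and $m\in\{0,1\}$,
\begin{align}
&\|F\|_{L^\infty}\lesssim\|F\|_{H^1_\chi L^2_y}^{1/4}\|\na F\|_{H^1_\chi H^1_y}^{3/4},\label{s1}\\
&r^{1+m}|F|^2\lesssim\sum_{i,j\le1}\|\p_\chi^i\Omega^jF\|\,\|r^m\p_r\p_\chi^i\Omega^jF\| .\label{s2}
\end{align}
\end{lemma}

\begin{proof}
Fix $\chi$ and split the Fourier integral in $y$ at $|\xi|=\Lambda$. Since $|\xi|^{4/3}\le|\xi|+|\xi|^2$, we get
\[
\|F\|_{L^\infty_y}\lesssim\Lambda\|F\|_{L^2_y}+\Lambda^{-1/3}\|\na F\|_{H^1_y}.
\]
Optimizing in $\Lambda$ and using $H^1_\chi\subset L^\infty_\chi$ gives \eqref{s1}.

For \eqref{s2}, let $\theta$ be the polar angle. The one-dimensional Sobolev inequality bounds $|F|^2$ by the sum of the integrals $\iint|F_{ij}|^2\,d\chi\,d\theta$, where $F_{ij}=\p_\chi^i\Omega^jF$ and $i,j\le1$. We conclude with
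\[
r^{1+m}\iint|F_{ij}|^2\,d\chi\,d\theta\le2\int_r^\infty\!\!\iint|F_{ij}|\,|\p_rF_{ij}|\,(r')^{1+m}\,d\chi\,d\theta\,dr' .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:pt}
Let $3\le k\le N$ and $|I|\le k-3$. Then
\begin{align}
&|Z^I(\sigma,g,h,A_+,A_-)|\lesssim\tau^{-1}X_k\quad\text{everywhere},\label{pt1}\\
&|Z^I(\sigma,g,h)|\lesssim\tau^{-7/6}X_k\quad\text{for }r\le\tau/4 .\label{pt2}
\end{align}
In particular, $|U|_{K-3}\lesssim\e_1\tau^{-1}$.
\end{lemma}

\begin{proof}
The bounds for $A_\pm$ and $h$ follow from \eqref{leib}. For $(\sigma,g)$ in the region $r\ge\tau/4$ we use \eqref{s2} with $m=0$. It remains to treat $(\sigma,g)$ in the region $r\le\tau/4$.

{\bf Step 1. A gain for the gradient.} Let $f=-g+\p_\chi h+\tau\QQ J^\perp$. By \eqref{p3}, $\|f\|_{k-1}\lesssim\tau^{-1/2}X_k$. For $|I'|\le k-1$ put $(\varsigma,\eta)=Z^{I'}(\sigma,g)$. Commuting \eqref{eqF} and writing $\tau\p_\tau=S-y\cdot\na$, we find
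\[
\tau\na\cdot\eta=y\cdot\na\varsigma-S\varsigma,\qquad \tau\na\varsigma=y\cdot\na\eta-S\eta+Z^{I'}f,\qquad \curl\eta=0 .
\]
Let $\varphi$ be a smooth function of $y/\tau$ that equals $1$ for $r\le\tau/4$ and vanishes for $r\ge\tau/2$. Multiplying the first two identities by $\varphi$ gives
\[
\|\varphi\na\cdot\eta\|+\|\varphi\na\varsigma\|\le\tfrac12\bigl(\|\varphi\na\eta\|+\|\varphi\na\varsigma\|\bigr)+C\tau^{-3/2}X_k .
\]
The identity $\|\na a\|^2=\|\na\cdot a\|^2+\|\curl a\|^2$, applied to $a=\varphi\eta$, shows that
\[
\|\varphi\na\eta\|\le\|\varphi\na\cdot\eta\|+C\tau^{-1}\|\eta\|.
\]
After absorbing the terms with the factor $\frac12$, we conclude that
\begin{equation}\label{int}
\|\varphi\na Z^{I'}(\sigma,g)\|\lesssim\tau^{-3/2}X_k,\qquad |I'|\le k-1 .
\end{equation}

{\bf Step 2. The pointwise bound.} Let $F=\varphi Z^I(\sigma,g)$. Then $\|F\|_{H^1_\chi L^2_y}\lesssim\tau^{-1/2}X_k$. Each derivative of $\varphi$ gains a factor $\tau^{-1}$, so \eqref{int} gives $\|\na F\|_{H^1_\chi H^1_y}\lesssim\tau^{-3/2}X_k$. By \eqref{s1}, $\|F\|_{L^\infty}\lesssim\tau^{-5/4}X_k$, which is stronger than required.
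\end{proof}

\subsection{Top-order energy estimates}

\begin{proposition}\label{prop:top}
We have $\|U\|_N\lesssim\e\tau^{C\e_1}$. Consequently, $X_N\lesssim\e\tau^2$.
\end{proposition}

\begin{proof}
Multiply \eqref{sym} by $\tau\cA^0(U)^{-1}$. The linear part of the resulting equation is made of the operators in \eqref{comm}, see \eqref{linpart}. It commutes with every $Z$, provided $\Omega$ acts as a Lie derivative on the two planar vectors contained in $U$. We apply $Z^I$ with $|I|\le N$, and then multiply by $\tau^{-1}\cA^0(U)$. This gives
\[
\cA^0\p_\tau Z^IU+\sum_{i=1}^2\cA^i\p_iZ^IU+\cA^3DZ^IU+\tau^{-1}\mathcal G'(0)Z^IU=F_I .
\]
Each term of $F_I$ is at least quadratic in $U$ and contains at most $N+1$ derivatives, with at most $N$ on any one factor. Hence $\|F_I\|\lesssim|U|_n\|U\|_N$.

We take the inner product with $Z^IU$. The matrices $\cA^i$ are symmetric, $\mathcal G'(0)\ge0$, and $|\p_\tau U|\lesssim|U|_1$ by \eqref{sym}. Since $n\le K-3$, Lemma \ref{lem:pt} yields
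\[
\frac{d}{d\tau}\sum_{|I|\le N}\int\cA^0Z^IU\cdot Z^IU\,d\chi\,dy\lesssim|U|_n\|U\|_N^2\lesssim\frac{\e_1}{\tau}\|U\|_N^2 .
\]
Gronwall's inequality and \eqref{init} give the first claim. The second follows from $X_N\lesssim\tau^{7/6}\|U\|_N$.
\end{proof}

\begin{corollary}\label{cor:Y}
The quantity $Y:=X_{K+8}$ satisfies $Y\lesssim\e_1\tau^{1/50}$.
\end{corollary}

\begin{proof}
For $\tau\le4$ this follows from \eqref{init}. For $\tau\ge4$ we apply Lemma \ref{lem:interp} to each term of \eqref{X}, with $\vartheta=8/(N-K)=8/N_*\le1/100$. This gives $Y\lesssim\e_1^{1-\vartheta}(\e\tau^2)^{\vartheta}$.
\end{proof}

In particular $Y/\tau\lesssim\e_1$. By Lemmas \ref{lem:prod} and \ref{lem:pt},
\begin{equation}\label{Ybd}
|(U,\sigma,g,h,A_+,A_-)|_{K+5}\lesssim\tau^{-1}Y,\qquad \|\omega_\pm\|_{K+7}\lesssim\tau^{-1}Y,\qquad \|U\|_{K+8}\lesssim\tau^{-1/2}Y .
\end{equation}

\subsection{Estimates on the nonlinear terms}

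The quadratic part of $\cN_\pm$ is $\cQ_\pm(w_+,w_-)$, where
\[
\cQ_\pm(f_+,f_-)=\pm\tfrac12\na^\perp(f_+^\perp\cdot f_-)-\tfrac12\bigl((\curl f_+)f_-^\perp+(\curl f_-)f_+^\perp\bigr).
\]
If $f_+$ and $f_-$ are divergence free, then
\begin{align*}
\na^\perp(f_+^\perp\cdot f_-)&=f_+\cdot\na f_--f_-\cdot\na f_+,\\
(\curl f_+)f_-^\perp+(\curl f_-)f_+^\perp&=f_+\cdot\na f_-+f_-\cdot\na f_+-\na(f_+\cdot f_-).
\end{align*}
The interaction of two Alfv\'en waves is therefore the incompressible one:
\begin{equation}\label{AA}
\cQ_\pm(A_+,A_-)=-A_\mp\cdot\na A_\pm+\tfrac12\na(A_+\cdot A_-).
\end{equation}
The next proposition shows that all other interactions decay faster than $\tau^{-2}$.

\begin{proposition}\label{prop:non}
We have $\|J\|_{K+3}\lesssim\tau^{-2}Y^2$. The remainder $\cR_\pm=\cN_\pm-\cQ_\pm(A_+,A_-)$ satisfies
\begin{equation}\label{R}
\|\cR_\pm\|_K\lesssim\e_1^2\tau^{-17/8}.
\end{equation}
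\end{proposition}

\begin{proof}
{\bf Step 1. A first bound for $\cN_\pm$.} By \eqref{comp} and \eqref{Ybd},
\[
\|J\|_{K+3}\lesssim\|(\omega_+,\omega_-)\|_{K+3}|U|_{K+3}\lesssim\tau^{-2}Y^2 .
\]
Since $G_+^\perp\cdot G_-=-2g^\perp\cdot h$, we have
\[
2(1+\sigma)q=A_+^\perp\cdot w_-+G_+^\perp\cdot A_--2g^\perp\cdot h .
\]
Every term on the right contains a factor $A_\pm$ or $h$. We estimate that factor in $L^2$ and the others by \eqref{Ybd}. This gives $\|q\|_{K+4}\lesssim\tau^{-2}Y^2$, and so $\|\cN_\pm\|_{K+3}\lesssim\tau^{-2}Y^2$.

{\bf Step 2. Decay of the Alfv\'en part away from the axis.} By \eqref{eqA},
\[
r\p_rZ^IA_\pm=(S+1\mp\p_\chi)Z^IA_\pm-\PP Z^I(\tau\cN_\pm).
\]
By Step 1, $\|r\p_rZ^IA_\pm\|\lesssim\tau^{-1}Y(1+Y)$ for $|I|\le K+3$. Inequality \eqref{s2} with $m=1$ then yields
\begin{equation}\label{far}
|Z^IA_\pm|\lesssim\tau^{-2}Y(1+Y)\qquad\text{for }r\ge\tau/4,\quad|I|\le K+1 .
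\end{equation}

{\bf Step 3. Proof of \eqref{R}.} We write
\[
\cR_\pm=\bigl[\cQ_\pm(A_+,G_-)+\cQ_\pm(G_+,A_-)\bigr]+\cQ_\pm(G_+,G_-)+\bigl[\cN_\pm-\cQ_\pm(w_+,w_-)\bigr].
\]

{\it Alfv\'en--fast terms.} After at most $K$ differentiations, the first bracket is a sum of products of components of $Z^{I_1}A_\pm$ and $Z^{I_2}G_\mp$, with $|I_1|,|I_2|\le K+1$. For $r\le\tau/4$ we take the first factor in $L^2$ and use \eqref{pt2} for the second. For $r\ge\tau/4$ we use \eqref{far} for the first factor and take the second in $L^2$. The total is
\[
\lesssim\tau^{-13/6}Y^2+\tau^{-5/2}Y^2(1+Y).
\]

{\it Fast--fast terms.} Since $\curl G_\pm=0$, we have $\cQ_\pm(G_+,G_-)=\mp\na^\perp(g^\perp\cdot h)$. Hence
\[
\|\cQ_\pm(G_+,G_-)\|_K\lesssim|g|_{K+1}\|h\|_{K+1}\lesssim\tau^{-13/6}Y^2 .
\]

{\it Cubic terms.} By the last line of \eqref{bj}, the second bracket equals
\[
\mp\na^\perp(\sigma q)-\sigma J^\perp+\tfrac12\bigl((\p_\tau+D)q\bigr)w_-^\perp-\tfrac12\bigl((\p_\tau-D)q\bigr)w_+^\perp .
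\]
By \eqref{p2}, \eqref{p3} and Lemma \ref{lem:pt}, we have $\|q\|_{K+1}+\|\p_\tau q\|_K+\|J\|_K\lesssim\tau^{-3/2}Y$. By \eqref{Ybd}, the norm $\|\cdot\|_K$ of the bracket is $\lesssim\tau^{-5/2}Y^2$.

We conclude by Corollary \ref{cor:Y}, because $-\frac{13}6+\frac2{50}<-\frac{17}8$ and $-\frac52+\frac3{50}<-\frac{17}8$.
\end{proof}

\subsection{Energy estimates for the fast waves}

\begin{proposition}\label{prop:fast}
We have $\tau^{1/2}\|(\sigma,g)\|_K+\tau^{7/6}\|h\|_K\lesssim\e+\e_1^2$.
\end{proposition}

\begin{proof}
Let $|I|\le K+1$. By \eqref{comm}, $Z^I\sigma$ solves \eqref{wave} with $J$ replaced by $J_I=\tau^{-1}Z^I(\tau J)$.

{\bf Step 1. Low frequencies.} The equation $D\sigma+\frac12\na\cdot(w_+-w_-)=0$ shows that $\int\sigma\,dy$ does not depend on $\chi$. It vanishes for large $|\chi|$, so it vanishes identically. This property is preserved by $\p_\tau$ and by each $Z$. If $F(y)$ has mean zero and is supported in a fixed ball, then $|\widehat F(\xi)|\lesssim|\xi|\,\|F\|_{L^2_y}$, and therefore
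\begin{equation}\label{low}
\||\na|^{-s}F\|_{L^2_y}\lesssim\|F\|_{L^2_y}\qquad\text{for }0\le s\le5/3 .
\end{equation}

{\bf Step 2. The energy inequality.} For $\lambda\in\{0,\frac23\}$ put $\psi=\tau^{1/2}|\na|^{-1-\lambda}Z^I\sigma$. Then
\[
\p_\tau^2\psi-D^2\psi-\Delta\psi+\frac{\psi}{4\tau^2}=\tau^{1/2}|\na|^{-1-\lambda}\curl J_I .
\]
Let $\mathcal E^2=\|\p_\tau\psi\|^2+\|\tau^{-1}\p_\chi\psi\|^2+\|\na\psi\|^2+\frac14\|\tau^{-1}\psi\|^2$. We multiply the equation by $\p_\tau\psi$. The terms produced by differentiating $\tau^{-1}$ have a favorable sign, so
\[
\mathcal E(\tau)\lesssim\mathcal E(2)+\int_2^\tau s^{1/2}\||\na|^{-\lambda}J_I(s)\|\,ds .
\]
By \eqref{low} and \eqref{init}, $\mathcal E(2)\lesssim\e$.

For $\lambda=0$, Proposition \ref{prop:non} gives $\|J_I\|\lesssim\tau^{-2}Y^2$. For $\lambda=\frac23$ we use the Hardy--Littlewood--Sobolev inequality $\||\na|^{-2/3}F\|_{L^2(\R^2)}\lesssim\|F\|_{L^{6/5}(\R^2)}$. In each term of $J_I$ we take the factor coming from $\omega_\pm$ in $L^2$, and the factor coming from $w_\mp/(1+\sigma)$ in $L^\infty_\chi L^3_y$. We bound the latter norm by interpolation between $L^\infty_\chi L^2_y$ and $L^\infty$. By \eqref{comp} and \eqref{Ybd},
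\[
\||\na|^{-2/3}J_I\|\lesssim\|(\omega_+,\omega_-)\|_{K+1}\|U\|_{K+2}^{2/3}|U|_{K+1}^{1/3}\lesssim\tau^{-5/3}Y^2 .
\]
In both cases the integrand is $\lesssim\e_1^2s^{-7/6+1/25}$, which is integrable. Hence $\mathcal E\lesssim\e+\e_1^2$.

{\bf Step 3. Conclusion.} The fields $Z^Ig$ and $Z^Ih$ are gradients. By \eqref{eqF} and \eqref{comm},
\[
\|Z^Ig\|=\||\na|^{-1}\p_\tau Z^I\sigma\|,\qquad \|Z^Ih\|=\tau^{-1}\||\na|^{-1}\p_\chi Z^I\sigma\| .
\]
The case $\lambda=0$ of Step 2 therefore gives the bound for $(\sigma,g)$. The case $\lambda=\frac23$ gives
\[
\tau^{1/2}\||\na|^{-2/3}Z^I\sigma\|+\tau^{-1/2}\||\na|^{-5/3}Z^I\sigma\|\lesssim\e+\e_1^2 .
\]
Interpolating with exponents $\frac23$ and $\frac13$, we obtain $\||\na|^{-1}Z^I\sigma\|\lesssim(\e+\e_1^2)\tau^{-1/6}$ for all $|I|\le K+1$. This gives the bound for $\|h\|_K$.
\end{proof}

\subsection{Energy estimates for the Alfv\'en waves}\label{ss:alf}

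Let $a_\pm=\tau A_\pm$. By \eqref{eqA} and \eqref{AA},
\begin{equation}\label{rmhd}
(\tau\p_\tau\mp\p_\chi)a_\pm+\PP(a_\mp\cdot\na a_\pm)=\tau^2\PP\cR_\pm,\qquad \na\cdot a_\pm=0 .
\end{equation}
This is the incompressible Els\"asser system in the time $\log\tau$, with the projection taken in $y$. Corollary \ref{cor:Y} cannot be used for its quadratic term, which has no decay to spare. We use the separation of $a_+$ and $a_-$ instead.

\begin{proposition}\label{prop:alf}
We have $\tau\|(A_+,A_-)\|_K\lesssim\e+\e_1^2$ and $\|\cN_\pm\|_{K-1}\lesssim\e_1^2\tau^{-41/20}$.
\end{proposition}

\begin{proof}
For $|I|\le K$, commuting \eqref{rmhd} with $Z^I$ gives
\begin{equation}\label{rmhdI}
(\tau\p_\tau\mp\p_\chi)Z^Ia_\pm+\PP(a_\mp\cdot\na Z^Ia_\pm)=\PP C^I_\pm+\PP Z^I(\tau^2\cR_\pm).
\end{equation}
Here $C^I_\pm$ is a linear combination of terms $Z^{I_1}a_\mp\cdot\na Z^{I_2}a_\pm$ with $|I_1|+|I_2|\le K$ and $|I_2|\le K-1$. In each of them one factor has at most $K-2$ derivatives in total, and can be estimated in $L^\infty$.

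{\bf Step 1. Weighted estimate.} Let $\gamma=1/20$, and define
\[
\cW_\pm^2=\sum_{|I|\le K}\|u_\pm^\gamma Z^Ia_\pm\|^2 .
\]
The weight $u_\pm$ does not depend on $y$ and satisfies $(\tau\p_\tau\mp\p_\chi)u_\pm=0$. We take the inner product of \eqref{rmhdI} with $u_\pm^{2\gamma}Z^Ia_\pm$. This field is divergence free in $y$, so the projections can be dropped. The transport term then integrates to zero, because $\na\cdot a_\mp=0$.

Since $|\p_\chi u_\pm^\gamma|=\gamma u_\pm^\gamma$, the Sobolev inequality gives $\|u_\pm^\gamma Z^{I'}a_\pm\|_{L^\infty}\lesssim\cW_\pm$ for $|I'|\le K-2$. By \eqref{ansatz}, it follows that
\[
\|u_\pm^\gamma C^I_\pm\|\lesssim\|a_\mp\|_K\cW_\pm\lesssim\e_1\cW_\pm .
\]
On the support we have $u_\pm^\gamma\le\tau^{1/10}$. Together with \eqref{R}, this yields
\[
\tau\frac{d}{d\tau}\cW_\pm^2\lesssim\e_1\cW_\pm^2+\e_1^2\tau^{-1/40}\cW_\pm .
\]
By Gronwall's inequality and \eqref{init}, for $\e_1$ small,
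\[
\cW_\pm\lesssim(\e+\e_1^2)\tau^{C\e_1}\lesssim\e_1\tau^{1/40}.
\]

{\bf Step 2. Separation.} The product of the two weights is $u_+^\gamma u_-^\gamma=\tau^{1/10}$. Hence, whenever $|I'|,|I''|\le K$ and one of them is at most $K-2$,
\begin{equation}\label{sep}
\bigl\||Z^{I'}a_+|\,|Z^{I''}a_-|\bigr\|\lesssim\tau^{-1/10}\cW_+\cW_-\lesssim\e_1^2\tau^{-1/20}.
\end{equation}

{\bf Step 3. Unweighted estimate.} We take the inner product of \eqref{rmhdI} with $Z^Ia_\pm$, and bound $C^I_\pm$ by \eqref{sep}. This gives
\[
\tau\frac{d}{d\tau}\|Z^Ia_\pm\|^2\lesssim\e_1^2\tau^{-1/20}\|Z^Ia_\pm\| .
\]
Integrating from $\tau=2$ proves the first claim. Finally, $\cN_\pm=\tau^{-2}\cQ_\pm(a_+,a_-)+\cR_\pm$, so the second claim follows from \eqref{sep} and \eqref{R}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf Step 1. Improvement of the ansatz.} By \eqref{init} and Propositions \ref{prop:fast} and \ref{prop:alf}, there is $C_1\ge1$, depending only on $N_*$, with two properties: $X_K\le C_1\e$ on $[2,4]$, and \eqref{ansatz} implies $X_K\le C_1(\e+\e_1^2)$. We take $\e_1=4C_1\e$, and we choose $\e_0$ so small that $C_1\e_1\le\frac14$ and all earlier smallness conditions hold. Then \eqref{ansatz} implies $X_K\le\e_1/2$.

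Under the ansatz, $U$ is small in $W^{1,\infty}$. By Lemma \ref{lem:local} the solution continues past any finite $\tau^*$, and by continuity the ansatz continues to hold. The solution therefore exists for all $\tau\ge2$. The estimates \eqref{main1} follow from Lemma \ref{lem:pt} and Proposition \ref{prop:alf}.

{\bf Step 2. Return to Cartesian coordinates.} By \eqref{cone}, the sets $\{2\le t\le9\}$ and $\{\tau>2\}$ together cover a neighborhood of $\cC$ in $\{t\ge2\}$. Extending by $(0,B_0)$ outside $\cC$, we obtain a smooth solution of \eqref{FFE} on $[2,\infty)\times\R^3$. For $\tau\ge2$ we have
\[
|z_\pm|=e^{\mp\chi}|w_\pm|\lesssim\e/u_\pm\le\e,\qquad |\sigma|\lesssim\e .
\]
On the rest of $\cC\cap\{t\ge2\}$ the local theory gives the same bound by $C\e$. Hence $|B|^2-|E|^2\ge\frac12$.

Any other smooth solution with the same data equals $(0,B_0)$ outside $\cC$, by Lemma \ref{lem:speed}. The set of times up to which it agrees with ours is closed. It is also open, by Lemmas \ref{lem:sym} and \ref{lem:local}. This proves uniqueness.
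\end{proof}

\section{Proof of Theorem \ref{thm2}}

System \eqref{FFE} is invariant under space-time dilations, so we may assume $R=1/4$. Global existence and uniqueness follow from Theorem \ref{thm1} by a translation in time.

\subsection{Estimates for Cartesian derivatives}

The fields $Z$ do not include $\p_t$ or $\p_3$. We recover these derivatives by moving the center of the scaling field $S$.

\begin{lemma}\label{lem:cart}
Estimate \eqref{main2} holds, and
\begin{equation}\label{Ncart}
\int_0^\infty(1+t)^{41/40}\|\cN_\pm(t)\|_{H^{N_*}}^2\,dt\lesssim\e^4 .
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1. Powers of $S$.} Consider first a solution as in Theorem \ref{thm1}, and let $k\le N_*$. The field $S$ commutes with multiplication by $e^{\pm\chi}$. Thus \eqref{main1} gives
\begin{equation}\label{Sk}
|S^kz_\pm|\lesssim\frac{\e}{u_\pm},\qquad |S^k\sigma|\lesssim\frac{\e}{(u_+u_-)^{1/2}}\qquad\text{on }\cC\cap\{\tau\ge2\}.
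\end{equation}
Since $t\le\tau^2$ on $\cC$, it also gives
\begin{equation}\label{SkN}
\int_{\{\tau\ge2\}}t^{41/40}|S^k\cN_\pm|^2\,dx\,dt\le\int_2^\infty\tau^{41/20}\|S^k\cN_\pm\|^2\,\tau\,d\tau\lesssim\e^4\int_2^\infty\tau^{-21/20}\,d\tau\lesssim\e^4 .
\end{equation}
The rest of $\cC\cap\{t\ge2\}$ is bounded, and there the local theory gives the same estimates.

{\bf Step 2. Moving the center.} Now let $(E,B)$ be the solution in Theorem \ref{thm2}. For $|t|\le1$, the local theory shows that the perturbation has size $O(\e)$ and is supported in $|x|\le\frac14+|t|$. For $\zeta=(\zeta_0,\zeta')\in\R^{1+3}$ with $|\zeta|\le\frac14$, the translate
\[
(E,B)(t-2+\zeta_0,\ x+\zeta')
\]
therefore satisfies the hypotheses of Theorem \ref{thm1}, after $\e_0$ is decreased. In the original coordinates, the scaling field of this translate is
\[
S_\zeta=(t+2)\p_t+x\cdot\na_x-\zeta\cdot\p_{t,x}.
\]
On the support of the perturbation, its functions $u_\pm$ are comparable to $\langle t\pm x_3\rangle$. So the analogues of \eqref{Sk} and \eqref{SkN} hold for $S_\zeta$ on $t\ge\frac14$, uniformly in $\zeta$.

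For a smooth function $f$ and a fixed point $(t,x)$, the quantity $S_\zeta^kf(t,x)$ is a polynomial in $\zeta$ of degree at most $k$. Its homogeneous part of degree $k$ is $(-\zeta\cdot\p_{t,x})^kf(t,x)$. The coefficients of such a polynomial are fixed linear combinations of its values at finitely many points $\zeta_l$ of the ball $|\zeta|\le\frac14$. Hence there are constants $c_{\beta,l}$ such that
\[
\p_{t,x}^\beta f=\sum_lc_{\beta,l}\,S_{\zeta_l}^kf\qquad\text{for }|\beta|=k .
\]
This proves \eqref{main2} and \eqref{Ncart} for $t\ge\frac14$. The interval $0\le t\le\frac14$ is covered by the local theory.
\end{proof}

\subsection{Stability and scattering}

\begin{proof}[Proof of Theorem \ref{thm2}]
{\bf Step 1. Duhamel's formula.} By \eqref{els}, the vector $\mathbf u=(v,b,\sigma)$ satisfies $\p_t\mathbf u=\mathcal L\mathbf u+\mathbf f$, where
\[
\mathcal L\mathbf u=(\p_3b-\na\sigma,\ \p_3v,\ -\na\cdot v),\qquad \mathbf f=(J^\perp,\na^\perp q,0)=\tfrac12(\cN_++\cN_-,\ \cN_+-\cN_-,\ 0).
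\]
The operator $\mathcal L$ generates a unitary group on $H^{N_*}$. By \eqref{Ncart} and the Cauchy--Schwarz inequality,
\[
\int_t^\infty\|\mathbf f(s)\|_{H^{N_*}}\,ds\lesssim\e^2(1+t)^{-1/80}.
\]
We define
\[
\mathbf u^\infty(t)=e^{t\mathcal L}\Bigl(\mathbf u(0)+\int_0^\infty e^{-s\mathcal L}\mathbf f(s)\,ds\Bigr).
\]
Then $\|\mathbf u^\infty(t)\|_{H^{N_*}}\lesssim\e$ and $\|\mathbf u(t)-\mathbf u^\infty(t)\|_{H^{N_*}}\lesssim\e^2(1+t)^{-1/80}$.

It remains to bound $q=E_3$. By \eqref{main2}, the function $z_\pm$ and its derivatives are $O(\e/(1+t))$ in the half-space $\pm x_3\ge0$. The formula for $q$ in \eqref{els} therefore gives $\|q(t)\|_{H^{N_*}}\lesssim\e^2(1+t)^{-1}$. This completes the proof of (1).

{\bf Step 2. Identification of the limit.} Write $\mathbf u^\infty=(v^\infty,b^\infty,\sigma^\infty)$. The quantity $\na\cdot b+\p_3\sigma$ is conserved by $e^{t\mathcal L}$, and it vanishes for $\mathbf u(0)$ and for $\mathbf f(s)$. So it vanishes for $\mathbf u^\infty$. Applying $\PP$ to the linear equations gives
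\[
(\p_t\mp\p_3)\PP(v^\infty\pm b^\infty)=0 .
\]
Thus $\PP(v^\infty\pm b^\infty)=\alpha_\pm(y,x_3\pm t)$ for some divergence-free profiles $\alpha_\pm$. Next set
\[
E^{\rm vac}=\bigl((\QQ v^\infty)^\perp,0\bigr),\qquad B^{\rm vac}=(\QQ b^\infty,\sigma^\infty).
\]
The formulas \eqref{max} show that these fields satisfy Maxwell's equations with zero charge and current. Now \eqref{main3} follows from Step 1. The bound for $\alpha_\pm-\PP z_\pm|_{t=0}$ is the estimate for $\mathbf u-\mathbf u^\infty$ at $t=0$.
\end{proof}

\section{Appendix}

\subsection{The equations in the two frames}

We treat both frames at once. Let $(s,D,\varkappa)$ stand for either $(t,\p_3,0)$ or $(\tau,\tau^{-1}\p_\chi,\tau^{-1})$. In both cases $[\p_s,D]=-\varkappa D$. We write $\hn=(\widehat\p_1,\widehat\p_2,\widehat\p_3)=(\p_1,\p_2,D)$, and $B_\perp=(B_1,B_2,0)$. Consider the system
\begin{equation}\label{frame}
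\left\{\begin{aligned}
&\p_sB+\hn\times E+\varkappa B_\perp=0,\qquad \hn\cdot B=0,\qquad E\cdot B=0,\\
&\rho E+\mathbf j\times B=0,\qquad\text{where}\quad\rho=\hn\cdot E,\quad \mathbf j=\hn\times B-\p_sE-\varkappa E_\perp .
\end{aligned}\right.
\end{equation}
In the first frame this is \eqref{FFE}.

\begin{lemma}\label{lem:els}
Write $E=(v^\perp,q)$ and $B=(b,1+\sigma)$, and assume $1+\sigma>0$. In the first frame, \eqref{frame} is equivalent to \eqref{els} with $z_\pm=v\pm b$. In the second frame, it is equivalent to \eqref{bj} with $w_\pm=v\pm b$.
\end{lemma}

\begin{proof}
Write $\mathbf j=(J,J_3)$. The first two equations of \eqref{frame} and the definitions of $\rho$ and $\mathbf j$ read
\begin{equation}\label{max}
\begin{aligned}
&(\p_s+\varkappa)b-Dv=\na^\perp q,&&\p_s\sigma+\na\cdot v=0,&&D\sigma+\na\cdot b=0,\\
&(\p_s+\varkappa)v-Db+\na\sigma=J^\perp,&&J_3=\curl b-\p_sq,&&\rho=-\curl v+Dq .
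\end{aligned}
\end{equation}
Sums and differences give the first two lines of \eqref{els} or \eqref{bj}. They also give
\[
\pm J_3-\rho=\curl(v\pm b)\mp(\p_s\pm D)q .
\]
The condition $E\cdot B=0$ reads $(1+\sigma)q=-v^\perp\cdot b=\frac12(v+b)^\perp\cdot(v-b)$. The first two components of $\rho E+\mathbf j\times B=0$ read
\[
(1+\sigma)J=\rho v+J_3b=-\tfrac12\bigl[(J_3-\rho)(v-b)+(-J_3-\rho)(v+b)\bigr].
\]
The third component follows from the first two, because $\rho E+\mathbf j\times B$ is orthogonal to $B$ and $B_3\ne0$.
\end{proof}

Since \eqref{els} and \eqref{bj} are equivalent, so are the two versions of \eqref{frame}.

\subsection{Symmetric hyperbolic form and local theory}

Define
\[
P=E\times B,\qquad V=\frac{P}{|B|^2},\qquad M=(1-|V|^2)B,\qquad U=(V,M-B_0).
\]

\begin{lemma}\label{lem:sym}
For small $U$, system \eqref{frame} is equivalent to a system
\begin{equation}\label{symgen}
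\cA^0(U)\p_sU+\sum_{i=1}^3\cA^i(U)\widehat\p_iU+\varkappa\,\mathcal G(U)=0
\end{equation}
together with the constraints $\hn\cdot B=0$ and $P\cdot B=0$, the electric field being $E=B\times V$. The constraints are propagated by \eqref{symgen}. The matrices $\cA^i$ are smooth and symmetric, $\cA^0(0)=I$, $\mathcal G(0)=0$, and $\mathcal G'(0)=\operatorname{diag}(1,1,2,1,1,0)$.
\end{lemma}

\begin{proof}
{\bf Step 1. The equations for $(P,B)$.} Given the first two equations of \eqref{frame}, a direct computation gives
\[
\p_sP+\hn\cdot T+\varkappa(P+P_3B_0)=-(\rho E+\mathbf j\times B),
\]
where $T=\frac12(|E|^2+|B|^2)I-E\otimes E-B\otimes B$. If $E\cdot B=0$, then $E=B\times V$ and
\[
T=\Pi I+V\otimes P-B\otimes M,\qquad \Pi=\tfrac12(1-|V|^2)|B|^2 .
\]
Conversely, if $P\cdot B=0$ and $E=B\times V$, then $E\cdot B=0$ and $E\times B=P$. Hence \eqref{frame} is equivalent to the two constraints together with
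\begin{equation}\label{PB}
\left\{\begin{aligned}
&\p_sP+\textstyle\sum_i\widehat\p_i(V_iP)+\hn\Pi-B\cdot\hn M+\varkappa(P+P_3B_0)=0,\\
&\p_sB+\textstyle\sum_i\widehat\p_i(V_iB)-B\cdot\hn V+\varkappa B_\perp=0 .
\end{aligned}\right.
\end{equation}

{\bf Step 2. Symmetry.} As a function of $(V,M)$,
\[
\Pi=\frac{|M|^2}{2(1-|V|^2)},\qquad \p_V\Pi=P,\qquad \p_M\Pi=B .
\]
Denote Hessians in $(V,M)$ by double primes. Then \eqref{PB} has the form \eqref{symgen} with
\[
\cA^0=\Pi'',\qquad \cA^i=(V_i\Pi)''-B_i\begin{pmatrix}0&I\\I&0\end{pmatrix},\qquad \mathcal G=(P+P_3B_0,\ B_\perp).
\]
The stated properties follow. The linear part of the system at $U=0$ is
\begin{equation}\label{linpart}
\begin{aligned}
&(\p_s+\varkappa)(V_1,V_2)+\na M_3-D(M_1,M_2),&&(\p_s+2\varkappa)V_3,\\
&(\p_s+\varkappa)(M_1,M_2)-D(V_1,V_2),&&\p_sM_3+\na\cdot(V_1,V_2).
\end{aligned}
\end{equation}

{\bf Step 3. The constraints.} Let $d=\hn\cdot B$. From \eqref{PB}, the relation $[\p_s,D]=-\varkappa D$ and the identity $d\Pi=P\cdot dV+B\cdot dM$ for the differential of $\Pi$, we obtain
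\[
\p_sd+\hn\cdot(Vd)+\varkappa d=0,\qquad (\p_s+V\cdot\hn)(P\cdot B)+2(\hn\cdot V+\varkappa)\,P\cdot B=0 .
\]
So both constraints persist if they hold initially.
\end{proof}

We use the following classical result of Kato \cite{Kato}; see also \cite[Chapter 2]{Maj}.

\begin{lemma}\label{lem:local}
Consider a quasilinear symmetric hyperbolic system on $\R^3$ that has the solution $U=0$, with coefficients smooth in time and in $U$ for $|U|\le2\delta$. Data in $H^\infty$ with $|U|<\delta$ give a unique local solution in $C_sH^\infty$. This solution continues as long as $|U|\le\delta$ and its first spatial derivatives are bounded. Given $m\ge3$ and a bounded time interval, data that are sufficiently small in $H^m$ give a solution on the whole interval, with $H^m$ norm bounded by a constant times the initial one.
\end{lemma}

\begin{lemma}[Finite speed of propagation]\label{lem:speed}
Let $(E,B)$ be a smooth solution of \eqref{FFE} on $\{t_0\le t\le t_1\}$ or on $\{2\le\tau\le\tau_1\}$. Suppose that it equals $(0,B_0)$ on the part of the initial hypersurface lying in the past light cone of a point. Then it equals $(0,B_0)$ at that point.
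\end{lemma}

\begin{proof}
We have $E\cdot\mathbf j=(B\times V)\cdot\mathbf j=V\cdot(\mathbf j\times B)=-\rho\,V\cdot E=0$. Therefore
\[
\p_t\tfrac12\bigl(|E|^2+|B-B_0|^2\bigr)+\na_x\cdot\bigl(E\times(B-B_0)\bigr)=0 .
\]
The modulus of the flux is at most the density, and the part of the past light cone lying in the region is compact. Integrating over this part, truncated at any time $t$, shows that the density vanishes there.
\end{proof}

\subsection{An interpolation lemma}

\begin{lemma}\label{lem:interp}
Let $\tau\ge4$, and let $f$ be one of $\sigma,g,h,A_\pm$. Put $\mathsf m_k=\sup_{\tau/2\le\tau'\le\tau}\|f(\tau')\|_k$. Then
\[
\mathsf m_k\lesssim\mathsf m_K^{1-\vartheta}\mathsf m_N^{\vartheta}\qquad\text{for }K\le k\le N,\quad \vartheta=\frac{k-K}{N-K}.
\]
\end{lemma}

\begin{proof}
It suffices to prove $\mathsf m_{k+1}^2\lesssim\mathsf m_k\mathsf m_{k+2}$ and to iterate. Let $F=Z^If$ with $|I|\le k$. The fields $\p_1,\p_2,\p_\chi,\Omega$ are skew-adjoint on each slice, so for them $\|ZF\|^2\le\|F\|\,\|Z^2F\|$.

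For $S$, consider $\Phi(s)=F(\tau e^s,\chi,e^sy)$ as an $L^2$-valued function on $[-\log2,0]$. Its $j$-th derivative is $(S^jF)(\tau e^s,\chi,e^sy)$, whose norm is comparable to $\|S^jF(\tau e^s)\|$. Taylor's formula gives
\[
\sup\|\Phi'\|\lesssim\ell^{-1}\sup\|\Phi\|+\ell\sup\|\Phi''\|\lesssim\ell^{-1}\mathsf m_k+\ell\,\mathsf m_{k+2}\qquad\text{for }0<\ell\le\tfrac13 .
\]
We choose $\ell=\frac13(\mathsf m_k/\mathsf m_{k+2})^{1/2}$ to conclude.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, \emph{Trans. Amer. Math. Soc.} 305 (1988), 175--191.

\bibitem{Bj} J. D. Bjorken, Highly relativistic nucleus-nucleus collisions: the central rapidity region, \emph{Phys. Rev. D} 27 (1983), 140--151.

\bibitem{BZ} R. D. Blandford and R. L. Znajek, Electromagnetic extraction of energy from Kerr black holes, \emph{Mon. Not. R. Astron. Soc.} 179 (1977), 433--456.

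\bibitem{Cai} Y. Cai, Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD, arXiv:2609.10009.

\bibitem{CL} Y. Cai and Z. Lei, Global well-posedness of the incompressible magnetohydrodynamics, \emph{Arch. Ration. Mech. Anal.} 228 (2018), 969--993.

\bibitem{CR} F. L. Carrasco and O. A. Reula, Covariant hyperbolization of force-free electrodynamics, arXiv:1602.01853.

\bibitem{God} S. K. Godunov, Symmetric form of the equations of magnetohydrodynamics (in Russian), \emph{Numerical Methods for Mechanics of Continuum Medium}, Novosibirsk (1972), 26--34.

\bibitem{GJ} P. Goldreich and W. H. Julian, Pulsar electrodynamics, \emph{Astrophys. J.} 157 (1969), 869--880.

\bibitem{GrJ} S. E. Gralla and T. Jacobson, Spacetime approach to force-free magnetospheres, \emph{Mon. Not. R. Astron. Soc.} 445 (2014), 2500--2534.

\bibitem{GT} Y. Guo and I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, \emph{Arch. Ration. Mech. Anal.} 207 (2013), 459--531.

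\bibitem{HXY} L.-B. He, L. Xu and P. Yu, On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves, \emph{Ann. PDE} 4 (2018), Art. 5.

\bibitem{JRZ} F. Jiang, X. Ren and Y. Zhou, On global-in-time solutions of incompressible MHD equations with small Alfv\'en numbers, arXiv:2604.23735.

\bibitem{Kato} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \emph{Arch. Ration. Mech. Anal.} 58 (1975), 181--205.

\bibitem{K1} S. Klainerman, Global existence for nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 33 (1980), 43--101.

\bibitem{K2} S. Klainerman, Uniform decay estimates and the Lorentz invariance of the classical wave equation, \emph{Comm. Pure Appl. Math.} 38 (1985), 321--332.

\bibitem{K3} S. Klainerman, Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions, \emph{Comm. Pure Appl. Math.} 38 (1985), 631--641.

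\bibitem{KS} S. Klainerman and T. C. Sideris, On almost global existence for nonrelativistic wave equations in 3D, \emph{Comm. Pure Appl. Math.} 49 (1996), 307--321.

\bibitem{Kom} S. S. Komissarov, Time-dependent, force-free, degenerate electrodynamics, \emph{Mon. Not. R. Astron. Soc.} 336 (2002), 759--766.

\bibitem{LBS} X. Li, A. M. Beloborodov and L. Sironi, Fast dissipation of colliding Alfv\'en waves in a magnetically dominated plasma, \emph{Astrophys. J.} 915 (2021), 101.

\bibitem{Maj} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, New York, 1984.

\bibitem{Miz} M. Mizuno, Continuation of force-free electrodynamics upon the loss of magnetic dominance, arXiv:2606.28317.

\bibitem{PM} H. P. Pfeiffer and A. I. MacFadyen, Hyperbolicity of force-free electrodynamics, arXiv:1307.7782.

\bibitem{Rip} B. Ripperda et al., Weak Alfv\'enic turbulence in relativistic plasmas II: current sheets and dissipation, arXiv:2105.01145.

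\bibitem{SMP} S. Solanki, J. Mahlmann and A. Philippov, Nonlinear decay of fast magnetosonic waves through weak turbulence: force-free electrodynamics simulations, arXiv:2606.19450.

\bibitem{Ten} J. M. TenBarge et al., Weak Alfv\'enic turbulence in relativistic plasmas. Part 1. Dynamical equations and basic dynamics of interacting resonant triads, arXiv:2105.01146.

\bibitem{TB} C. Thompson and O. Blaes, Magnetohydrodynamics in the extreme relativistic limit, \emph{Phys. Rev. D} 57 (1998), 3219--3234.

\bibitem{WZ} D. Wei and Z. Zhang, Global well-posedness of the MHD equations in a homogeneous magnetic field, \emph{Anal. PDE} 10 (2017), 1361--1406.

\bibitem{XZ} L. Xu and J. Zhang, Global existence and stability of viscous Alfv\'en waves in the large-box limit for MHD systems, arXiv:2505.20086.

\end{thebibliography}

\end{document}
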